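\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{NB}{Nota Bene}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ET}{ET}
\DeclareMathOperator{\ab}{ab}

\title[Equations over Arbitrary Free Products]{On Makanin--Razborov Diagrams over Arbitrary Free Products of Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm which, from a finite system of equations of length $\ell$, constructs a Makanin--Razborov diagram describing its solutions over all free products at once. Nothing is assumed about the factors. The diagram has depth $O(\ell)$, and both its size and the running time are $2^{O(\ell\log\ell)}$. The bound on the size is sharp.

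For infinite systems we show that finitely presented diagrams always exist precisely when the free product is equationally Noetherian. We also exhibit a $6$-generated group whose homomorphisms to a certain free product admit no diagram, even a countable one.
\end{abstract}
\maketitle

The subject of this paper is the solution set of a system of equations over a free product $G=\ast_{i\in I}G_i$ of arbitrary groups. Solving such a system ought to consist of two separate tasks: a combinatorial one, which depends on the system alone, and that of solving equations in the factors. We show that for a finite system the first task can be carried out once, for all free products, in singly exponential time. For infinite systems we show that such a description need not exist.

Over a free group, Makanin \cite{Mak} decided solvability, and Razborov \cite{Raz} described all solutions by what is now called a Makanin--Razborov diagram; see also \cite{KM,Sela1}. There are two extensions to free products. Casals-Ruiz and Kazachkov \cite{CK} constructed a diagram for $\Hom(H,G)$, where $H$ is finitely generated and $G$ is equationally Noetherian. Their construction is effective when the universal Horn theory of $G$ is decidable. Jaligot and Sela \cite{JS} proved, by compactness arguments, that a finitely presented group has one diagram serving for all free products. Later Sela \cite[Theorem 9.1]{SelaX} showed that the free product of two equationally Noetherian groups is equationally Noetherian; see \cite{GH} for generalisations.

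Neither \cite{CK} nor \cite{JS} bounds the size of the diagram. Even over a free group we know of no earlier elementary bound: Razborov's process is built on Makanin's scheme, which is not primitive recursive \cite{KP}. This leaves two questions, of which the second is stated as open in both \cite{CK} and \cite{JS}.

\begin{prob}\label{prob}\
\begin{enumerate}
\item Can a diagram for a finite system be computed with no assumption on the factors? How large must it be?
\item Is there a diagram for the homomorphisms from an arbitrary finitely generated group to an arbitrary free product?
\end{enumerate}
\end{prob}

We write a system as a presentation $H=\langle X\cup\cA\mid S\rangle$, where $X$ is a finite set of variables and $\cA$ is a finite, possibly empty, set of \emph{coefficients}. Its \emph{length} $\ell$ is the number of generators plus the total length of the relators. A \emph{valuation} in $G$ assigns to each coefficient an element of one of the factors. A \emph{solution} is a homomorphism $H\to G$ extending the valuation. Every finite system with constants from $G$ can be written in this way.

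\begin{defn*}
A \emph{diagram} for $H$ is a finite acyclic oriented graph with a root, carrying the following data.
\begin{itemize}
\item Each vertex $v$ carries a group $H_v$, with a distinguished image of each coefficient, and a finitely generated group $A(v)$ of automorphisms of $H_v$ fixing these images. The root carries $H$.
\item Each edge carries an epimorphism respecting the coefficients.
\item The group at each leaf is given as $P=F\ast P_1\ast\dots\ast P_k$, where $F$ is free and each coefficient is trivial or lies in some $P_j$.
\end{itemize}
A \emph{specialisation} of a leaf is a homomorphism $\psi\colon P\to G$ that extends the valuation and maps each $P_j$ into a conjugate of a factor. The diagram \emph{describes} the set of all compositions
\begin{equation}\label{eq:comp}
\psi\circ\pi_r\circ\theta_{r-1}\circ\dots\circ\pi_1\circ\theta_0,
\end{equation}
where $\pi_1,\dots,\pi_r$ label a path $v_0\to\dots\to v_r$ from the root to a leaf, $\theta_i\in A(v_i)$, and $\psi$ is a specialisation. The \emph{depth} is the maximal length of a path. The \emph{size} is the total number of vertices, edges and given generators of the groups $A(v)$.
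\end{defn*}

A specialisation is arbitrary on a basis of $F$, and on $P_j$ it is a conjugate of a solution of the relations of $P_j$ in a single factor. Our main results are as follows.

\begin{mainthm}\label{thmA}
There is an algorithm which, given a finite system of length $\ell$, constructs a diagram that describes its set of solutions over every free product and for every valuation. All groups in the diagram are given by finite presentations, and those at the leaves have presentations of length $O(\ell)$. The depth is $O(\ell)$. The size and the running time are $2^{O(\ell\log\ell)}$.
\end{mainthm}

Homomorphisms are output as compositions of substitutions, with exponents written in binary. Unfolding the diagram gives a tree of size $2^{O(\ell^2\log\ell)}$. For a free group $G$ and no coefficients, the leaves can be made free (Corollary \ref{cor:free}). The bound of Theorem \ref{thmA} is optimal.

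\begin{mainthm}\label{thmB}\
\begin{enumerate}
\item The equation $\prod_{i=1}^{2k}x_ia_ix_i^{-1}=1$, with coefficients $a_i$, has length $10k$. A diagram describing its solutions over all free products and for all valuations has at least $1\cdot3\cdots(2k-1)=2^{\Omega(k\log k)}$ leaves.
\item There are coefficient-free systems of arbitrarily large length $\ell$ for which every such diagram has $2^{\Omega(\ell/\log\ell)}$ leaves.
\end{enumerate}
\end{mainthm}

The last theorem answers Problem \ref{prob}(2) in the negative. Its systems are coefficient-free, and $G$ is called equationally Noetherian if each such system in finitely many variables is equivalent over $G$ to a finite subsystem.

\begin{mainthm}\label{thmC}\
\begin{enumerate}
\item A free product $G$ with at least two non-trivial factors is equationally Noetherian if and only if, for every finite $X$ and every $S\subseteq F(X)$, the solution set of $S$ in $G$ is described by a diagram for $F(X)$ with finitely presented groups.
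\item There are a $6$-generated group $H$ and a free product $G$ of two soluble groups such that no diagram for $H$ describes $\Hom(H,G)$. This remains true if one allows countably many vertices, arbitrary countable groups, arbitrary homomorphisms on the edges and arbitrary groups of automorphisms.
\end{enumerate}
\end{mainthm}

Thus the decidability hypothesis of \cite{CK} can be dropped for finite systems, and so can the Noetherian one, while for infinite systems the latter cannot. In some respects the earlier constructions give more. We do not claim that our vertex groups are limit groups or that our automorphism groups are modular, as in \cite{JS}, and we do not produce the NTQ systems of \cite{CK}. Nor does the algorithm certify that its epimorphisms are proper; the bound on the depth takes the place of this property.

The proof of Theorem \ref{thmA} uses neither the Makanin--Razborov process nor actions on real trees. We perform the cancellation in a solution gradually, by Stallings folds \cite{St} along bands, as in the band complexes of \cite{BF}. Only $O(\ell)$ of the steps change the group. The point is to order the folds so that all intermediate presentations stay short. For this we adapt the \emph{recompression} method of Je\.z \cite{Jez}, from which we take the idea of compressing a frequent pair of letters after freeing it from the ends of the variables. Recompression has already given graphs of exponential size that describe all solutions over a free group \cite{DJP}, even of size $2^{O(\ell\log\ell)}$ \cite{CDE}. Those graphs act on solutions by substitutions in an extended alphabet of constants, and do not provide quotients of $H$ or automorphisms of them. Our treatment of long powers is modelled on Razborov's periodic structures, see \cite{Raz,CK}.

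\section{Preliminaries}

\subsection{Free products}
A \emph{letter} is a non-trivial element of a factor. A word is \emph{reduced} if adjacent letters lie in different factors, and $\doteq$ denotes equality of words. We use the following standard consequences of the normal form theorem, see \cite[Chapter IV]{LS}.

An element of finite order is conjugate into a factor. The centraliser of $g\ne1$ lies in the conjugate of a factor containing $g$, if there is one, and is infinite cyclic otherwise. A non-empty reduced word equal to its inverse has odd length. If $U_1,U_2,U_3$ are reduced and $U_1U_2U_3=1$, then
\begin{equation}\label{eq:tri}
U_i\doteq p_ic_ip_{i+1}^{-1}\qquad(i\bmod 3),
\end{equation}
where the $c_i$ are either all empty, or are letters of one factor with $c_1c_2c_3=1$.

\subsection{Graphs and complexes}
A \emph{graph} $B$ consists of finite sets $V$ of vertices and $E$ of oriented edges, an origin map $E\to V$, and an involution $e\mapsto\bar e$ of $E$. The terminus of $e$ is the origin of $\bar e$. We allow $\bar e=e$; such an edge is a loop and is called \emph{self-inverse}. The groupoid $\Pi(B)$ is generated by the edges subject to $e\bar e=1$. Paths are multiplied from left to right. If $B$ is connected, a vertex group of $\Pi(B)$ is a free product of $r$ copies of $\Z$ and $k$ copies of $\Z/2$, where
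$$
2r+k=\Phi(B):=|E|-2|V|+2.
$$

A \emph{complex} $\K$ consists of a connected graph $B$ with a base vertex, a finite list of cyclic paths called \emph{relators}, and, for each coefficient, a closed path at the base vertex called its \emph{mark}. The \emph{group} $K(\K)$ is the vertex group of $\Pi(B)$ at the base vertex, modulo the relators. The \emph{size} of $\K$ is the number of edges and relators plus the total length of the relators and marks. Put $\Phi(\K)=\Phi(B)$. A \emph{labelling} is a morphism $\Pi(B)\to G$ killing the relators. It induces a homomorphism $K(\K)\to G$.

Throughout, $D$ is $\Z$ or $D_\infty$. We regard it as the group of a \emph{rose} $R_D$, which has one vertex and either one loop $a\neq \bar a$ or two self-inverse loops $s,t$. The \emph{translations} in $D$ are the powers of $a$, or of $ts$. They have sign $+1$ and are identified with integers. The other elements are \emph{reflections} and have sign $-1$.

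\subsection{Elementary transformations}
Each transformation below comes with an evident morphism of groupoids, by which the relators and marks are rewritten.

\subsubsection*{$\ET1$: Subdivision} Replace an edge $e\ne\bar e$ by a path $e_1e_2$ through a new vertex. Or replace a self-inverse edge by $e_1e_2\bar e_1$, where $e_1$ leads to a new vertex and $e_2$ is a self-inverse loop there.

\subsubsection*{$\ET2$: Tidying} Replace the relators by a list representing the same set of non-trivial conjugacy classes in $\Pi(B)$.

\subsubsection*{$\ET3$: Fold} Identify two distinct edges with a common origin, together with their inverses and their termini.

\subsubsection*{$\ET4$: Pinch} Write a relator as $\rho_1\rho_2$, identify the two ends of $\rho_1$, and replace the relator by the two relators $\rho_1$ and $\rho_2$.

\subsubsection*{$\ET5$: Collapse} Let $Z\subseteq B$ be a connected subgraph. Let $\varphi\colon\Pi(Z)\to D$ be a morphism which is onto on vertex groups and sends self-inverse edges to reflections. The \emph{$Z$-paths} of $\K$ are the maximal subpaths in $Z$ of the relators and marks; a relator lying wholly in $Z$ is read from some starting point. Replace $Z$ by $R_D$, sending all vertices of $Z$ to the vertex of $R_D$, and replace each $Z$-path $\omega$ by the reduced word for $\varphi(\omega)$.

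\medskip

Subdivisions, tidyings, folds of edges with distinct termini, and collapses with $\Phi(Z)=2$ are called \emph{invertible}.

\begin{lem}\label{lem:et}
Every elementary transformation induces an epimorphism of groups respecting the marks. An invertible transformation induces an isomorphism and preserves $\Phi$. Any other fold or collapse decreases $\Phi$. A pinch increases $\Phi$ by at most $2$.
\end{lem}
\begin{proof}
This is clear for $\ET1$ and $\ET2$.

Consider a fold of $e$ and $e'$. If their termini differ, we may assume that $e'$ is not a loop. Replace the generator $e'$ of $\Pi(B)$ by $\bar ee'$, which joins two distinct vertices. The fold contracts this generator, so it induces an isomorphism; $|E|$ drops by $2$ and $|V|$ by $1$. If the termini coincide, all paths lift, $|E|$ drops and $V$ is unchanged.

If $\rho_1$ is closed, a pinch only adds a relator. Otherwise it increases $\Phi$ by $2$ and adds to the vertex group a free factor generated by a conjugate of $\rho_1$, which the new relator kills.

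In a collapse, any two vertices of $Z$ are joined by a path in $Z$ with any prescribed value in $D$. Hence closed paths lift. The change of $\Phi$ is $2-\Phi(Z)$. The vertex group $W$ of $Z$ is infinite, so $\Phi(Z)\ge2$. If $\Phi(Z)=2$, then $W$ is $\Z$ or $D_\infty$, and the epimorphism $W\to D$ is an isomorphism. After contracting a spanning tree of $Z$, the collapse maps $W$ isomorphically onto $D$ and multiplies the remaining edges by elements of $D$ at their ends in $Z$. It is therefore an isomorphism.
\end{proof}

\section{Reducing solutions to complexes}\label{sec:red}

In this section we attach to a solution a family of labelled complexes, one for each way of performing part of the cancellation in the relators.

\begin{NB}
After introducing new variables, we assume that $H$ has $n$ generators, coefficients included, and $m\ge1$ relators, each of length exactly three. Here $n+m=O(\ell)$.
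\end{NB}

In this section and the next, fix a free product $G$, a valuation and a solution $h$.

\subsection{Partial cancellations}
For each generator $x$ take an interval $I_x$ whose unit subintervals spell the reduced word $h(x)$. By a \emph{point} we mean an integer point of one of these intervals. A point is \emph{inner} if it is not an endpoint of its interval.

A relator gives a triangle whose three sides are such intervals, suitably oriented. They spell words $U_1,U_2,U_3$, for which we fix a decomposition \eqref{eq:tri}. Each of the $3m$ corners gives a \emph{band}. For the corner between the sides $i-1$ and $i$, and for $0\le u\le|p_i|$, let $u^+$ be the point at distance $u$ from the start of side $i$, and $u^-$ the point at distance $u$ from the end of side $i-1$. Read in the direction of increasing $u$, the subintervals $[u,u']^+$ and $[u,u']^-$ spell the same word.

\begin{defn}
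A \emph{partial cancellation} $\kappa$ assigns to each band a \emph{core} $[\alpha,\beta]$, with integers $0\le\alpha\le\beta\le|p_i|$. It \emph{glues} $[\alpha,\beta]^+$ to $[\alpha,\beta]^-$ by $u^+\mapsto u^-$. Let $\sim_\kappa$ be the equivalence relation on points generated by the gluings and by identifying all endpoints of all the intervals $I_x$.

A set $C$ of points is \emph{admissible} for $\kappa$ if it is a union of $\sim_\kappa$-classes and contains the endpoints of the intervals and all the points $\alpha^\pm,\beta^\pm$. The smallest admissible set is denoted by $C(\kappa)$.
\end{defn}

An admissible set $C$ cuts the intervals into \emph{blocks}, and the gluings match blocks with blocks. Define a complex $\K(\kappa,C)$ as follows.
\begin{itemize}
\item The vertices are the $\sim_\kappa$-classes in $C$. The base vertex is the class of the endpoints.
\item The edges are the classes of oriented blocks under the equivalence generated by the gluings.
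\item Each band gives a \emph{corner relator}: the path $[0,\alpha]^+$ followed by the reverse of $[0,\alpha]^-$.
\item Each triangle gives a \emph{central relator}: for $i=1,2,3$ in turn, it runs along side $i$ from $\beta_i^+$ to $\beta_{i+1}^-$, where $[\alpha_i,\beta_i]$ is the core at the start of side $i$.
\item The mark of a coefficient $a$ is the path $I_a$. It has length at most one.
\end{itemize}
The relators are thus made of $9m$ subintervals, possibly degenerate, which we call \emph{segments}. Labelling each edge by the word it spells gives a labelling of the complex. Let $L(\kappa,C)$ be the total length of the relators. We write $\K(\kappa)$ and $L(\kappa)$ when $C=C(\kappa)$.

There are two extreme cases. In $\kappa_{\min}$ all cores are $[0,0]$. Then $\K(\kappa_{\min})$ has one vertex, its group is $H$ modulo the generators killed by $h$, and its labelling induces $h$. In $\kappa_{\max}$ all cores are $[0,|p_i|]$. Every non-empty relator of $\K(\kappa_{\max})$ then consists of three edges labelled by letters of one factor. In particular $L(\kappa_{\max})\le3m$.

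\subsection{Relating the complexes}

\begin{lem}\label{lem:rel}\
\begin{enumerate}
\item If $C'\subseteq C$ are admissible for $\kappa$, then $\K(\kappa,C)$ is obtained from $\K(\kappa,C')$ by one subdivision for each class in $C\setminus C'$.
\item Let $C$ be admissible for $\kappa$ and $\tilde\kappa$, and let these differ in one core. If $[0,0]$ is replaced by $[u,u]$, then $\K(\tilde\kappa,C)$ is obtained from $\K(\kappa,C)$ by a pinch. If the core is extended over one block, it is obtained by at most one fold. Both statements hold up to tidying.
\item The complex $\K(\kappa)$ has at most $6m+1$ vertices and $2n+18m$ edges, and $\Phi(\K(\kappa))\le2n+6m$.
\end{enumerate}
The transformations in {\rm(1)} and {\rm(2)} respect the labellings.
\end{lem}
\begin{proof}
(1) A class outside $C'$ meets the blocks of exactly one edge of $\K(\kappa,C')$, up to orientation. It meets each of them in one point or, if the edge is self-inverse, in two symmetric points. These two points differ, because a self-inverse block has odd length.

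(2) In the first case, pinch off the subpath of the central relator that runs from $u^-$ through the base vertex to $u^+$. In the second case the two newly glued blocks start at a common vertex. Fold them if they are not yet equivalent, and delete the resulting backtrack from the relator.

(3) Each vertex is the class of the endpoints or contains one of the $6m$ points $\alpha^+,\beta^+$. Take for $C$ the set of all points. By (2), $\K(\kappa,C)$ is obtained from $\K(\kappa_{\min},C)$ by folds, tidyings and at most $3m$ pinches. Since $\Phi(\K(\kappa_{\min}))\le 2n$, Lemma \ref{lem:et} and (1) give the bound on $\Phi$. Finally $|E|=\Phi+2|V|-2$.
\end{proof}

\section{The process}\label{sec:proc}

Our aim is to pass from $\K(\kappa_{\min})$ to $\K(\kappa_{\max})$ through complexes that belong to a finite list depending only on $\ell$. We find the route backwards, by repeatedly narrowing the cores.

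Let $c_0$ be a sufficiently large absolute constant; a value can be read off from the proofs below. Call a complex \emph{small} if it is obtained from a complex of size at most $c_0\ell$ by at most $c_0\ell$ subdivisions and pinches. The outcome of this section is the following statement.

\begin{prop}\label{prop:proc}
There is a sequence of elementary transformations from $\K(\kappa_{\min})$ to $\K(\kappa_{\max})$ which respects the labellings and contains at most $3m$ pinches. All its complexes are small, and the result of each collapse has size at most $c_0\ell$.
\end{prop}

\subsection{Narrowing the cores}
Let $\kappa$ be a partial cancellation such that $C=C(\kappa)$ contains an inner point. The \emph{turn} at an inner point of $C$ is the pair $(e,e')$ of edges of $\K(\kappa)$ given by the blocks before and after it. We identify $(e,e')$ with $(\bar e',\bar e)$. Since the intervals spell reduced words, $e'\ne\bar e$. Note that
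\begin{equation}\label{eq:turn}
\text{if $\alpha<u<\beta$ and $u^+\in C$, then $u^+$ and $u^-$ have the same turn.}
\end{equation}

Choose a turn $\tau$ that occurs. Call the points with turn $\tau$ the \emph{$\tau$-points}, and let $C'$ be $C$ with the $\tau$-points removed. A parameter $u$ in a core $[\alpha,\beta]$ is \emph{good} if both $u^+$ and $u^-$ lie in $C'$. Define $\kappa'$ as follows.
\begin{itemize}
\item If the core contains good parameters, replace it by $[\alpha',\beta']$, where $\alpha'$ is the first and $\beta'$ is the last of them. Its \emph{pieces} are $[\alpha,\alpha']$, if $\alpha$ is not good, and $[\beta',\beta]$, if $\beta$ is not good.
\item Otherwise replace it by $[0,0]$. We say that the core \emph{vanishes}, and its only \emph{piece} is $[\alpha,\beta]$.
\end{itemize}
The core $[0,0]$ is left unchanged. The set $C$ is admissible for $\kappa'$, and by \eqref{eq:turn} so is $C'$. Hence $C(\kappa')\subseteq C'\subsetneq C$. Also by \eqref{eq:turn}, every point of $C$ strictly inside a piece, on either side of its band, is a $\tau$-point.

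\begin{lem}\label{lem:size}
The turn $\tau$ can be chosen so that $L(\kappa')\le\max\{L(\kappa),45m\}$.
\end{lem}
\begin{proof}
Let $f(\tau)$ be the number of $\tau$-points strictly inside the segments of $\kappa$, summed over the $9m$ segments. The cores have $6m$ ends, where we count $\alpha$ and $\beta$ separately even if they are equal. Let $b(\tau)$ be the number of ends $u$ such that $u^+$ or $u^-$ is a $\tau$-point. Then
$$
\sum_\tau f(\tau)\ge L(\kappa)-9m,\qquad \sum_\tau b(\tau)\le12m,\qquad b(\tau)\le6m.
$$

Let the weight of a non-degenerate subinterval be one plus the number of points of $C'$ strictly inside it, and let a point have weight zero. Weight is subadditive under concatenation. The segments of $\kappa$ have total weight $L(\kappa)-f(\tau)$, and those of $\kappa'$ have total weight $L(\kappa',C')$. The latter segments are assembled from the former and from the two sides of each piece. There are at most $b(\tau)$ pieces, and each side of a piece has weight at most one. Therefore
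$$
L(\kappa')\le L(\kappa',C')\le L(\kappa)-f(\tau)+2b(\tau).
$$
If $L(\kappa)\ge33m$, then $\sum f(\tau)\ge24m\ge2\sum b(\tau)$, so some $\tau$ has $f(\tau)\ge2b(\tau)$. If $L(\kappa)<33m$, every $\tau$ gives $L(\kappa')\le45m$.
\end{proof}

\subsection{Restoring the cores}
Assume now that $L(\kappa),L(\kappa')\le45m$. By Lemma \ref{lem:rel}(3), both $\K(\kappa)$ and $\K(\kappa')$ have size $O(\ell)$. We describe transformations leading from $\K(\kappa')$ to $\K(\kappa)$, with one pinch for each vanishing core and no other pinches. Call $\tau$ \emph{periodic} if $\tau=(a,a)$, or if $\tau=(s,t)$ with $s$ and $t$ self-inverse.

\subsubsection*{Case 1: the turn is not periodic}
We claim that a piece has at most three blocks. Suppose that $e_1,e_2,e_3,e_4$ are consecutive blocks of a piece. The three turns between them equal $\tau$, and $e_i\ne e_{i+1}$. The equality of the first two turns then forces $(e_2,e_3)=(\bar e_2,\bar e_1)$, so $e_2$ is self-inverse. In the same way $e_3$ is self-inverse. Thus $\tau$ is periodic, a contradiction.

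Subdivide $\K(\kappa')$ to $\K(\kappa',C)$. For each vanishing core, pinch from $[0,0]$ to $[\alpha,\alpha]$. Then extend the cores over the pieces, one block at a time. By Lemma \ref{lem:rel}(2), we reach $\K(\kappa,C)=\K(\kappa)$ after at most $3m$ pinches and $18m$ folds.

Each of these operations removes at most one vertex. So every complex on the way has at most $27m+1$ vertices, and its relators have total length at most $L(\kappa)+36m$. As $\Phi=O(\ell)$ throughout, all these complexes have size $O(\ell)$.

\subsubsection*{Case 2: the turn is periodic}
Call $a,\bar a$, or respectively $s,t$, the \emph{$\tau$-letters}. They are loops at one vertex of $\K(\kappa)$, and so form a rose $R_D$. Since $\tau$ occurs in a reduced word, every reduced word in the $\tau$-letters spells a reduced word of $G$. Hence the labelling embeds $D$ in $G$. Every block of a piece is adjacent to a $\tau$-point on at least one side of the band, and is therefore a $\tau$-letter.

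Let $C^*\subseteq C$ be the smallest admissible set for $\kappa'$ that contains the endpoints of all $C$-blocks other than $\tau$-letters, and the points $\alpha^\pm$ of the vanishing cores. A block that is not a $\tau$-letter lies in no piece. So two such blocks are equivalent for $\kappa'$ if and only if they are equivalent for $\kappa$, and their endpoints fall into at most $2n+18m$ classes of $\sim_{\kappa'}$. Thus $C^*$ consists of $O(\ell)$ classes.

Subdivide $\K(\kappa')$ to $\K(\kappa',C^*)$, and for each vanishing core pinch from $[0,0]$ to $[\alpha,\alpha]$. This gives a small complex $\K(\kappa'',C^*)$, where $\kappa$ is obtained from $\kappa''$ by extending the cores over the pieces. Each edge of this complex is either a single $C$-block that is not a $\tau$-letter, or a reduced word in the $\tau$-letters. Let $Z$ be the subgraph formed by the edges of the second kind. Let $\varphi\colon\Pi(Z)\to D$ send each edge to its word. The value of a self-inverse edge has order two, so it is a reflection.

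The graph of $\K(\kappa)$ is obtained from that of $\K(\kappa'',C^*)$ by subdividing to $C$ and folding along the pieces. All these operations take place inside $Z$, and they turn $Z$ into $R_D$. They preserve the number of components of $Z$ and are onto on its vertex groups. Hence $Z$ is connected and $\varphi$ is onto on vertex groups. Collapsing along $\varphi$ therefore gives the graph of $\K(\kappa)$, with its labelling and its marks.

Each relator of $\K(\kappa'',C^*)$ is mapped to the corresponding relator of $\K(\kappa)$ with some backtracks $w\bar w$ inserted, where $w$ is the path in $R_D$ given by a piece. The collapse reduces the image of each $Z$-path, and so removes these backtracks. A relator lying wholly in $Z$ has trivial value, because $D$ embeds in $G$. So the collapsed complex has relators of total length at most $L(\kappa)$, and a tidying turns it into $\K(\kappa)$.

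\begin{proof}[Proof of Proposition \ref{prop:proc}]
Start from $\kappa_{\max}$ and narrow repeatedly, choosing $\tau$ by Lemma \ref{lem:size}. Then $L\le45m$ at every stage. Since $C(\kappa)$ strictly decreases, we arrive at some $\kappa^*$ for which $C(\kappa^*)$ has no inner point. Each core of $\kappa^*$ is a point or a single block. Hence $\K(\kappa^*)$ is obtained from $\K(\kappa_{\min})$ by a pinch for each core with $\alpha>0$ and at most $3m$ folds, through complexes of size $O(\ell)$. From there we follow the narrowings in reverse order, using Cases 1 and 2. A core that has become $[0,0]$ stays so, and thus each band is pinched at most once.
\end{proof}

\section{Periodic structures}

Between two given complexes there may be infinitely many collapses. In this section we show that there are few of them up to automorphisms.

\begin{defn}
A \emph{periodic structure} on a complex $\K$ consists of
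\begin{itemize}
\item a connected subgraph $Z$ and a choice of $D$;
\item a morphism $\varepsilon\colon\Pi(Z)\to\{\pm1\}$ equal to $-1$ on self-inverse edges;
\item a value $\nu(\omega)\in D$ for each $Z$-path $\omega$.
\end{itemize}
Let $\F$ be the set of morphisms $\varphi\colon\Pi(Z)\to D$ that are onto on vertex groups, have sign $\varepsilon$, and agree with $\nu$ on the $Z$-paths.
\end{defn}

All $\varphi\in\F$ give the same collapsed complex $\K'$, which can be written down from the periodic structure.

\begin{prop}\label{prop:per}
Let $\K$ be small and let $\K'$ have size at most $c_0\ell$. In time $2^{O(\ell\log\ell)}$ one can decide whether $\F$ is empty and, if it is not, construct
\begin{itemize}
\item a finitely presented quotient $\overline K$ of $K(\K)$, on which every $\varphi\in\F$ induces an epimorphism $\varphi_*\colon\overline K\to K(\K')$;
\item a set $\Theta$ of $\ell^{O(1)}$ automorphisms of $\overline K$ fixing the marks;
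\item a subset $\F_0\subseteq\F$ with $2^{O(\ell\log\ell)}$ elements,
\end{itemize}
such that for every $\varphi\in\F$ we have $\varphi_*=(\varphi_0)_*\circ\theta$ with $\varphi_0\in\F_0$ and $\theta\in\langle\Theta\rangle$. If $\Phi(Z)=2$, then $\overline K=K(\K)$.
\end{prop}
\begin{proof}
Note that $Z$ has $O(\ell)$ edges and that the values $\nu(\omega)$ have total length $O(\ell)$.

Regard the $Z$-paths as the edges of an auxiliary graph $\Omega$ on the vertex set of $Z$. Let $\Omega_0,\dots,\Omega_q$ be its components, isolated vertices included. Number them so that, if any of them contains a closed path of sign $-1$, then $\Omega_0$ does. Choose a vertex $v_j\in\Omega_j$ and a simple path $\xi_j$ in $Z$ from $v_0$ to $v_j$, with $\xi_0$ trivial. For $v\in\Omega_j$ choose a simple path $\eta_v$ in $\Omega_j$ from $v_j$ to $v$.

\smallskip\noindent\emph{Step 1: the quotient.}
Let $W$ be the vertex group of $\Pi(Z)$ at $v_0$, with the basis given by a spanning tree. If $D=\Z$, we may assume that $\varepsilon$ is trivial, since otherwise $\F$ is empty. Then $W$ is free, and we put $\overline W=\Lambda=W^{\ab}$.

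If $D=D_\infty$, we may likewise assume that some basis element $\sigma$ has sign $-1$. Let $\Lambda$ be the free abelian group on symbols $[g]$, one for each basis element $g\ne\sigma$. Put $\overline W=\Lambda\rtimes\langle\sigma\mid\sigma^2\rangle$, where $\sigma$ acts by $-1$. Map $W$ onto $\overline W$ by sending $\sigma$ to $\sigma$, and $g$ to $[g]$ or $[g]\sigma$ according to its sign.

In both cases each $\varphi\in\F$ factors through $\overline W$ and restricts to an epimorphism $N\colon\Lambda\to\Z$. Let $\overline\Pi$ and $\overline K$ be the quotients of $\Pi(Z)$ and $K(\K)$ obtained by imposing the relations of $\overline W$. If $\Phi(Z)=2$ and $\F\ne\emptyset$, then $\varphi$ is injective on $W$, so $\overline W=W$.

Let $W_j\le\overline W$ be the image of $\xi_j\,\pi_1(\Omega_j,v_j)\,\xi_j^{-1}$, and let $\Lambda_0$ be generated by all the subgroups $\Lambda\cap W_j$. Take bases of the groups $\pi_1(\Omega_j,v_j)$ given by spanning trees. Then $\Lambda_0$ is generated by the set $M$ of images of basis elements of sign $+1$ and of products of two basis elements of sign $-1$ from the same component. For $w\in M$, the integer $N(w)$ is determined by $\nu$ and $\varepsilon$, and $|N(w)|=O(\ell)$.

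Using the Smith normal form, which is computable with its transformation matrices in polynomial time \cite{KB}, choose a basis $z_1,\dots,z_r$ of $\Lambda$ such that $\Lambda_0$ has finite index in $\langle z_1,\dots,z_k\rangle$. The values $N(z_1),\dots,N(z_k)$ are also determined by $\nu$ and $\varepsilon$. We write $\Lambda$ additively.

\smallskip\noindent\emph{Step 2: the automorphisms.}
Let $\vartheta$ be a sign-preserving automorphism of $\overline W$, and let $g_0,\dots,g_q\in\Lambda$ satisfy $\vartheta(g)=g_jgg_j^{-1}$ for all $g\in W_j$. An arrow of $\overline\Pi$ from $v\in\Omega_i$ to $v'\in\Omega_j$ has a unique expression $\eta_v^{-1}\xi_i^{-1}g\,\xi_j\eta_{v'}$ with $g\in\overline W$. Replacing $g$ by $g_i^{-1}\vartheta(g)g_j$ defines an automorphism of $\overline\Pi$ that fixes the vertices. It fixes every $Z$-path, since for these $i=j$ and $g\in W_j$. So it acts on $\F$ by precomposition. Extended by the identity on the edges outside $Z$, it fixes all relators and marks, and gives an automorphism of $\overline K$. Let $\Theta$ consist of the following automorphisms and their inverses.

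\emph{Transvections.} Let $j>k$, and let $w\in M$ or $w=z_i$ with $i>k$, $i\neq j$. Write $f(z)$ for the $j$-th coordinate of $z\in\Lambda$, so that $f$ vanishes on $w$ and on $\Lambda_0$. Put $\vartheta(z)=z+2f(z)w$ and $\vartheta(\sigma)=\sigma$. If $W_l\subseteq\Lambda$, take $g_l=0$. Otherwise $f(z)$ has the same value for all $z\sigma\in W_l$, and we take $g_l=f(z)w$. The required condition holds because conjugation by $y\in\Lambda$ sends $z\sigma$ to $(z+2y)\sigma$.

\emph{Twists.} Take $\vartheta$ to be the identity, $g_l=z_i$ for one $i$ and one $l$ with $W_l\subseteq\Lambda$, and all other $g_j$ equal to zero.

\smallskip\noindent\emph{Step 3: normalisation.}
Let $\varphi\in\F$. A transvection adds $\pm2N(w)$ to $N(z_j)$ and does not change the other values $N(z_i)$. It can be used to decrease $|N(z_j)|$ whenever $|N(z_j)|>|N(w)|>0$. Apply transvections until $\sum_{j>k}|N(z_j)|$ is minimal. If $N(w)\neq0$ for some $w\in M$, then $|N(z_j)|\le|N(w)|$ for all $j>k$. Otherwise $N(z_1)=\dots=N(z_k)=0$, and the non-zero $N(z_j)$ have a common absolute value, which is $1$ because $N$ is onto. In both cases $|N(z_j)|=O(\ell)$ for $j>k$.

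Twists do not change $N$. Suppose that $D=D_\infty$. If $W_0\subseteq\Lambda$, the twists with $l=0$ conjugate $\varphi(\sigma)$ by arbitrary translations, since $N$ is onto. We use them to arrange $\varphi(\sigma)\in\{s,t\}$. If $W_0\not\subseteq\Lambda$, then $\varphi(\sigma)$ is determined by $N$ and $\nu$.

Now let $l\ne0$. If $W_l\subseteq\Lambda$, the twists at $l$ multiply $\varphi(\xi_l)$ by arbitrary translations, without changing $\varphi$ on $\overline W$ or on the other $\xi_j$. We arrange that $\varphi(\xi_l)$ is $1$ or $s$, according to its sign. If $W_l\not\subseteq\Lambda$, take a closed path $\rho$ in $\Omega_l$ at $v_l$ of sign $-1$. Then
$$
\varphi(\xi_l)\,\varphi(\rho)\,\varphi(\xi_l)^{-1}=\varphi(\xi_l\rho\xi_l^{-1}).
$$
The reflection $\varphi(\rho)$ is given by $\nu$, and it commutes with no non-trivial translation. So $\varphi(\xi_l)$ is determined by its sign and by the restriction of $\varphi$ to $\overline W$. Finally, the values $\varphi(\eta_v)$ are given by $\nu$.

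Thus a normalised $\varphi$ is determined by $O(\ell)$ integers of absolute value $O(\ell)$ and at most one further binary choice. For each of these $2^{O(\ell\log\ell)}$ candidates, the values on the edges can be computed, and membership in $\F$ tested, in polynomial time. Let $\F_0$ be the set of candidates that pass the test.
\end{proof}

\section{The finite graph $\Gamma$}

We now collect all the transformations that can occur, for all free products and all solutions, into one graph. Put $d=4n+15m$.

\begin{prop}\label{prop:graph}
In time $2^{O(\ell\log\ell)}$ one can construct an oriented graph $\Gamma$ with the following properties.
\begin{enumerate}
\item Each vertex carries a finitely presented group with images of the coefficients, and each edge carries an epimorphism respecting them. Some edges are declared invertible, and these carry isomorphisms with known inverses.
\item Every small complex is a vertex and carries its own group.
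\item For every free product, valuation and solution, there is a path from $\K(\kappa_{\min})$ to $\K(\kappa_{\max})$ with at most $d$ non-invertible edges, whose composite map commutes with the two homomorphisms to $G$ given by the labellings.
\end{enumerate}
\end{prop}
\begin{proof}
We take complexes with their vertices and edges numbered, and allow any renumbering after a transformation. There are $2^{O(\ell\log\ell)}$ complexes of size at most $c_0\ell$. Under $c_0\ell$ subdivisions and pinches, the number of edges stays $O(\ell)$ and the total length of the relators stays $O(\ell^2)$. So there are $\ell^{O(1)}$ choices at each step, and $2^{O(\ell\log\ell)}$ small complexes in all. Take them as vertices. Join them by an edge for each transformation $\ET1$--$\ET4$ between two of them, and declare the edge invertible if the transformation is.

Next consider a small complex $\K$ with a periodic structure for which $\K'$ has size at most $c_0\ell$. There are $2^{O(\ell)}$ choices of $Z$ and $\varepsilon$. Each $Z$-path is followed by an edge outside $Z$, which survives in $\K'$, or is the last part of a relator or mark. So there are $O(\ell)$ $Z$-paths, and $2^{O(\ell)}$ choices of $\nu$. If $\F\ne\emptyset$, apply Proposition \ref{prop:per} and add
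\begin{itemize}
\item a vertex carrying $\overline K$, with an invertible loop for each element of $\Theta$;
\item an edge to it from $\K$, carrying the quotient map;
\item an edge from it to $\K'$ for each element of $\F_0$.
\end{itemize}
The edges of the last two kinds are declared invertible if $\Phi(Z)=2$. The inverses of all invertible edges are explicit from the proof of Lemma \ref{lem:et}. This gives (1) and (2).

By Proposition \ref{prop:per}, the sequence of Proposition \ref{prop:proc} is realised by a path in $\Gamma$. Along the sequence, $\Phi$ starts at a value at most $2n$, increases by at most $6m$ in total, and stays non-negative. So there are at most $2n+6m$ non-invertible folds and collapses, each contributing at most two non-invertible edges. Together with the pinches this gives at most $3m+2(2n+6m)=d$ such edges.
\end{proof}

\section{The diagram and main results}

\subsection{Finite systems}
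A \emph{terminal structure} on a complex $\K$ is a family $Y_1,\dots,Y_k$ of connected subgraphs, no two sharing an edge, such that each non-empty relator, each non-empty mark and each self-inverse edge lies in one of them.

Choose in each $Y_j$ a spanning tree and a vertex $y_j$, taking the base vertex of $\K$ if it lies in $Y_j$. These trees and the edges outside the $Y_j$ form a connected graph $B_0$ with no self-inverse edges. Replacing each remaining edge of $Y_j$ by the closed path at $y_j$ that it determines, we obtain
\begin{equation}\label{eq:leaf}
K(\K)=F\ast P_1\ast\dots\ast P_k.
\end{equation}
Here $F$ is the free vertex group of $B_0$, and $P_j$ is the group of $Y_j$ and its relators, joined to the base vertex along a spanning tree of $B_0$. Each non-empty mark lies in some $P_j$.

\begin{proof}[Proof of Theorem \ref{thmA}]
Delete the non-invertible edges from $\Gamma$, and let $\Delta$ be a component of the remaining graph, ignoring orientations. Choose a vertex and a spanning tree of $\Delta$. Use the tree to identify all groups in $\Delta$ with the group $K_\Delta$ of the chosen vertex. The edges of $\Delta$ outside the tree become automorphisms of $K_\Delta$ fixing the coefficients. Let $A(\Delta)$ be the group they generate. Every path in $\Delta$ then induces an element of $A(\Delta)$.

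The diagram has a root, carrying $H$ and the trivial group of automorphisms, and vertices $(\Delta,i)$ for $0\le i\le d$, carrying $K_\Delta$ and $A(\Delta)$. It has a leaf for each complex of size at most $c_0\ell$ with a terminal structure, carrying the group \eqref{eq:leaf}. There are three kinds of edges.
\begin{itemize}
\item Each set of generators of $H$ gives a one-vertex complex, whose group is $H$ modulo these generators. If this complex lies in $\Delta$, the quotient map gives an edge from the root to $(\Delta,0)$.
\item Each non-invertible edge of $\Gamma$ from $\Delta$ to $\Delta'$ gives edges $(\Delta,i)\to(\Delta',i+1)$ for $0\le i<d$.
\item If the complex of a leaf lies in $\Delta$, the isomorphism \eqref{eq:leaf} gives an edge from each $(\Delta,i)$ to the leaf.
\end{itemize}
Discard the vertices that lie on no path from the root to a leaf. The depth is at most $d+2$. A complex of size at most $c_0\ell$ has $2^{O(\ell\log\ell)}$ terminal structures, so the bounds on size and time follow from Proposition \ref{prop:graph}.

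All maps in the diagram respect the coefficients, so every composition \eqref{eq:comp} is a solution. Conversely, let $h$ be a solution over some free product $G$. The edges that occur in the relators and marks of $\K(\kappa_{\max})$ are labelled by letters. Colour each of them by the factor containing its label; then every relator has a single colour. The components of the colour classes, together with each remaining self-inverse edge taken by itself, form a terminal structure.

The labelling maps the vertex groups of a coloured component into a factor. It maps a self-inverse edge to an involution, which is conjugate into a factor. Hence it induces a specialisation $\psi$ of this leaf. Cut the path of Proposition \ref{prop:graph}(3) at its non-invertible edges. Each part lies in a component $\Delta$ and induces an element of $A(\Delta)$. This expresses $h$ in the form \eqref{eq:comp}.
\end{proof}

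\begin{cor}\label{cor:free}
For a finite coefficient-free system of length $\ell$, one can construct in time $2^{O(\ell\log\ell)}$ a diagram of depth $O(\ell)$ that describes its solutions over every free group and whose leaves have no factors $P_j$.
\end{cor}
\begin{proof}
Regard the target as a free product of infinite cyclic groups. Below each leaf $F\ast P_1\ast\dots\ast P_k$ add the quotient $F\ast\Z^{r_1}\ast\dots\ast\Z^{r_k}$, where $\Z^{r_j}$ is the torsion-free abelianisation of $P_j$, with automorphism group $\prod GL_{r_j}(\Z)$. Below that add the free group obtained by projecting each non-trivial $\Z^{r_j}$ to its first coordinate. After an automorphism, any homomorphism $\Z^{r_j}\to\Z$ factors through this projection.
\end{proof}

\subsection{Lower bounds}

\begin{proof}[Proof of Theorem \ref{thmB}]
(1) Let $G=\Z^k\ast\langle y_1\rangle\ast\dots\ast\langle y_k\rangle$, and let $e_1,\dots,e_k$ be a basis of $\Z^k$. Let $\mu$ be a partition of $\{1,\dots,2k\}$ into pairs, numbered from $1$ to $k$. Give the two coefficients of the $j$-th pair the values $e_j$ and $e_j^{-1}$.

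The sequence $y_1e_1y_1^{-1},\ y_1e_1^{-1}y_1^{-1},\ \dots,\ y_ke_ky_k^{-1},\ y_ke_k^{-1}y_k^{-1}$ has product $1$. Reorder it by the Hurwitz moves $(g,g')\mapsto(gg'g^{-1},g)$, which preserve the product. We obtain a solution $h$ such that, for $i$ in the $j$-th pair, $h(x_i)\equiv y_j$ modulo the normal closure of $\Z^k$.

Suppose that $h=\psi\circ\chi$, where $\chi\colon H\to P$ is a composition ending at a leaf and $\psi$ is a specialisation. Write $P=P'\ast P''$, where $P'$ is the free product of those $P_j$ that contain a coefficient. Then $\psi(P')\subseteq\Z^k$. The normal closure $Q$ of $P'$ is the free product of the groups $gP'g^{-1}$, $g\in P''$, so that $Q^{\ab}=\bigoplus_{g\in P''}(P')^{\ab}$.

Let $g_i$ be the image of $\chi(x_i)$ in $P/Q=P''$. Reading the equation in $Q^{\ab}$ gives
$$
\sum_{i\,:\,g_i=g}a_i=0\quad\text{in }(P')^{\ab},\qquad\text{for every }g\in P''.
$$
Applying $\psi$ modulo the normal closure of $\Z^k$, we see that $g_i\ne g_{i'}$ when $i$ and $i'$ lie in different pairs. Also $a_i\neq0$ in $(P')^{\ab}$, since $\psi(a_i)\ne1$. Hence $a_i+a_{i'}=0$ in $(P')^{\ab}$ for every pair $\{i,i'\}$ of $\mu$. The valuation attached to another partition violates one of these relations, so it extends to no specialisation of this leaf. Thus there are at least as many leaves as partitions.

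(2) Let $q_1,\dots,q_k$ be the first $k$ odd primes, and let $H=\ast_{i=1}^k(D_\infty\times\Z/q_i)$. Using repeated squaring, $H$ has a presentation of length $O(k\log k)$. For $T\subseteq\{1,\dots,k\}$, let $h_T\colon H\to G_T$ be the quotient map killing $\Z/q_i$ for $i\notin T$. As the factors of $G_T$ we take the groups $D_\infty\times\Z/q_i$ for $i\in T$, and two copies of $\Z/2$ for each $i\notin T$.

Write $h_T=\psi\circ\chi$ as above; here $\chi$ is onto. Let $i\notin T$. If $\chi(\Z/q_i)$ were non-trivial, it would lie, together with its centraliser, in a conjugate of some $P_j$. Then $h_T$ would map the $i$-th copy of $D_\infty$ into a conjugate of a factor, which is false. So $\chi$ kills $\Z/q_i$ for $i\notin T$. Since $P$ maps onto $G_T$, the odd primes dividing $|P^{\ab}|$ are exactly the $q_i$ with $i\in T$. Hence there are at least $2^k$ leaves.
\end{proof}

\subsection{Infinite systems}

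\begin{proof}[Proof of Theorem \ref{thmC}]
(1) If $G$ is equationally Noetherian, choose a finite subsystem $S_0$ equivalent to $S$. Precede the diagram of Theorem \ref{thmA} for $\langle X\mid S_0\rangle$ by the quotient map from $F(X)$.

Conversely, suppose that $G$ is not equationally Noetherian. There are only countably many diagrams with finitely presented groups, so it suffices to find uncountably many solution sets in a fixed number of variables.

Linear groups are equationally Noetherian \cite{BMR}, so $G\not\cong D_\infty$. Hence $G$ contains hyperbolic elements $\gamma_1,\gamma_2$ with different axes in its Bass--Serre tree. Edge stabilisers are trivial, so each $g\ne1$ has either a unique fixed vertex or an axis, and commuting non-trivial elements have the same one. It follows that for all $g,g'\ne1$ there is $\gamma\in\langle\gamma_1,\gamma_2\rangle$ with $[g,\gamma g'\gamma^{-1}]\ne1$. Indeed, otherwise both $\gamma_1$ and $\gamma_2$ would preserve the vertex or axis of $g$.

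By assumption there are words $s_1,s_2,\ldots\in F(X)$ and tuples $\mathbf g_1,\mathbf g_2,\ldots$ in $G$ such that $s_j(\mathbf g_i)=1$ for $j<i$ and $s_i(\mathbf g_i)\ne1$. Add variables $y,y_1,y_2$, and put $\mathbf p_i=(\mathbf g_i,\gamma_1^i,\gamma_1,\gamma_2)$. For fixed $i$ define
$$
w_{i,0}=s_i,\qquad w_{i,j}=[\,w_{i,j-1},\ u_j\,yy_1^{-j}\,u_j^{-1}\,]\quad(1\le j<i),
$$
choosing the words $u_j\in F(y_1,y_2)$ in turn so that $w_{i,j}(\mathbf p_i)\ne1$. The word $w_i=w_{i,i-1}$ vanishes at $\mathbf p_j$ for $j>i$, because $s_i$ does, and for $j<i$, because $yy_1^{-j}$ does. So $\mathbf p_i$ solves the system $\{w_j=1\mid j\in T\}$ if and only if $i\notin T$. Different sets $T$ therefore give different solution sets.

(2) We use a group of P.~Hall \cite{Hall}. Let $E$ be the group of matrices
$$
\begin{pmatrix}1&f_1&f_3\\0&x^k&f_2\\0&0&1\end{pmatrix},\qquad k\in\Z,\quad f_1,f_2,f_3\in\Z[x^{\pm1}].
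$$
It is soluble, and is generated by $\operatorname{diag}(1,x,1)$ and the elementary matrices $e_{12}(1)$ and $e_{23}(1)$. The elements $z_i=e_{13}(x^i)$, $i\in\Z$, form a basis of a central free abelian subgroup. For $T\subseteq\Z$, the group $E_T=E/\langle z_i\mid i\in T\rangle$ is non-abelian, and $z_i$ survives in it if and only if $i\notin T$.

Let $G_1$ and $G_2$ be two copies of the direct sum of all the groups $E_T$, and put $G=G_1\ast G_2$. Let $E'$ be a second copy of $E$, and put
$$
H=\langle\, E\ast E'\mid [z_i,z_i']=1,\ i\in\Z\,\rangle.
$$
The maps $E\to E_T\le G_1$ and $E'\to E_{\Z\setminus T}\le G_2$ define a homomorphism $h_T\colon H\to G$.

Suppose that a diagram of the kind allowed in the statement describes $\Hom(H,G)$. There are only countably many homomorphisms from $H$ to the groups at its leaves. So there are $T\ne T'$ and one homomorphism $\chi\colon H\to P=F\ast P_1\ast\dots\ast P_k$ such that $h_T=\psi\circ\chi$ and $h_{T'}=\psi'\circ\chi$ for specialisations $\psi,\psi'$. We may assume that there is $i\in T'\setminus T$. Then $h_T(z_i)\ne1$ and $h_{T'}(z_i')\ne1$, so $\chi(z_i)$ and $\chi(z_i')$ are non-trivial commuting elements.

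The centraliser of $\chi(z_i)$ contains the non-abelian group $\chi(E)$. Hence $\chi(z_i)$ lies in a conjugate of some $P_j$. This conjugate contains $\chi(E)$ and $\chi(z_i')$, and therefore also $\chi(E')$. It follows that $h_T(H)$ lies in a conjugate of a factor of $G$. This is impossible, since $h_T(H)$ meets both $G_1$ and $G_2$ non-trivially.
\end{proof}

\end{document}
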